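# ESTIMATION IN QUANTUM SPIN GLASSES IN POLYNOMIAL TIME

Claude

*Autonomous unpublished manuscript*

The transverse-field Sherrington–Kirkpatrick model, the Heisenberg spin glass and the quantum $p$-spin glass are exponential families of quantum states in which every site interacts with every other. We show that a quantum computer can estimate all the couplings of such a model from copies of its Gibbs state in polynomial time, at every fixed positive temperature, the glassy phase included. The same holds for every nonrandom $k$-local qubit Hamiltonian with bounded total interaction per site, with no assumption on geometry or degree. In that case the degree of the polynomial does not depend on the temperature. The starting point is Chatterjee's representation of the pseudolikelihood score by an exchangeable pair, which retains a meaning when conditional probabilities do not.

*AMS subject classifications.* 62F10, 62F12, 81P50, 82B44.

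*Key words and phrases.* Quantum spin glass, Hamiltonian learning, pseudolikelihood, Stein's method, consistency.

## 1. Introduction and main results.

**1.1. Statement of the problem.** Consider a quantum system with $n\ge2$ sites, which are either qubits or Majorana fermions. For qubits, a *monomial* is a tensor product of Pauli matrices. For fermions, it is a product of distinct Majorana operators, multiplied by a phase that makes it Hermitian; here $n$ is even and the system is stored in $n/2$ qubits by the Jordan–Wigner map. The *support* of a monomial is the set of sites that occur in it.

Fix $k\ge2$, and let $\mathcal W$ be the set of monomials supported on at most $k$ sites. The *terms* $P_1,\dots,P_m$ are the members of $\mathcal W$ other than the identity $I$; for fermions we keep only those of even degree. Thus $m\le|\mathcal W|\le(4n)^k$, and a term commutes with every monomial whose support is disjoint from its own. For $\theta\in\mathbb R^m$, put

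$$
H_\theta=\sum_{a=1}^m\theta_aP_a,\qquad \rho_\theta=\frac{e^{-H_\theta}}{Z(\theta)},\qquad Z(\theta)=\operatorname{tr}e^{-H_\theta}.\tag{1}
$$

The inverse temperature is included in $\theta$. We are given $N$ independent copies of $\rho_\theta$, and wish to estimate $\theta$ in polynomial time.

When each site belongs to a bounded number of known interactions, much is understood. After the work of [2] and [13], Bakshi, Liu, Moitra and Tang [3] found a polynomial time algorithm for every fixed temperature. On lattices, nearly optimal algorithms are now available [4, 10, 20], and metastable states may replace Gibbs states [4, 19, 20]. These proofs use bounded degree or geometry. Chen, Anshu and Nguyen [10] ask what can be done when a particle interacts with an extensive number of others.

Among dense random models, the Sachdev–Ye–Kitaev (SYK) model has been treated recently. Anshu, Arunachalam, Chen and Hwang [1] showed that polynomially many copies suffice, using the fact that its partition function is comparable to its mean. Schmidhuber and Zlokapa [18] obtained polynomial time for the quartic model, as an application of an expansion for mean field systems up to the glass transition.

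This leaves the spin glasses themselves at low temperature. Classically they can be learned by regressing each spin on the others (Chandrasekaran and Klivans [8]), and so can all models with bounded total interaction per site (Klivans and Meka [14]). But a noncommuting Gibbs state provides no conditional law of one site given the rest. We solve both problems in the quantum setting.

**1.2. The estimator.** Chatterjee [9] analyzed maximum pseudolikelihood in classical spin glasses by means of the following observation. Let $\sigma'$ be obtained from a configuration $\sigma$ by resampling one random spin, so that $(\sigma,\sigma')$ is an exchangeable pair. If $H$ is the sufficient statistic, then the normalized pseudolikelihood score equals

$$
\mathbb E\big(H(\sigma)-H(\sigma')\mid\sigma\big).
$$

So the score is the expected decrease of the sufficient statistic in one step of a reversible chain, and it can be controlled without knowing whether the chain mixes. We take this description as the definition.

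Let $x\in\mathbb R^m$ be a trial parameter. Write $G=H_x$, $\operatorname{ad}_GY=[G,Y]$ and $Y(z)=e^{izG}Ye^{-izG}$. Let $T=\tanh(\operatorname{ad}_G/4)$, a linear map on matrices. For $W\in\mathcal W$ define

$$
L=L_{x,W}=\tfrac12(W-TW)=(1+e^{\operatorname{ad}_G/2})^{-1}W\tag{2}
$$

and

$$
\mathcal A_{x,W}(Y)=L^*LY+YL^*L-2L^*YL+[T(L^*L),Y].\tag{3}
$$

The matrix $T(L^*L)$ is anti-Hermitian, so $\mathcal A_{x,W}$ preserves Hermitian matrices. The map $-\frac12\mathcal A_{x,W}$ is a reversible quantum Markov generator of the type constructed in [11, 12], though we need no results about such generators. The *mean score* is the vector $S(x)$ with coordinates

$$
S_a(x)=\frac1{|\mathcal W|}\sum_{W\in\mathcal W}\operatorname{tr}\big(\rho_\theta\,\mathcal A_{x,W}(P_a)\big).\tag{4}
$$

To compare with [9], suppose that $G$ and $P_a$ are diagonal, and that $W$ flips one spin, taking $\sigma$ to $\sigma'$. With $\Delta=G(\sigma')-G(\sigma)$, the matrix $\mathcal A_{x,W}(P_a)$ is diagonal, with entries

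$$
2(1+e^{\Delta/2})^{-2}\big(P_a(\sigma)-P_a(\sigma')\big).
$$

This is a summand of Chatterjee's score, with the flip probability $(1+e^\Delta)^{-1}$ replaced by a reversible rate within a factor 2 of it.

We solve $S(x)=0$ by stochastic approximation [17]. There are two tuning constants, a positive integer $b$ and a number $\mu\in(0,1]$. Let

$$
\Theta=\Big\{x:\sum_{a:\,i\in\operatorname{supp}P_a}|x_a|\le b\text{ for every site }i\Big\},\qquad\Lambda=nb.
$$

Then $\Lambda\ge2$, and $\sum_a|x_a|\le\Lambda$ on $\Theta$. Lemma 2.2 below describes a measurement of one copy of $\rho_\theta$ that gives an unbiased estimate $\hat S(x)$ of $S(x)$. Starting from $x_1=0$, and using a fresh copy at each step, set

$$
x_{j+1}=\operatorname{Proj}_\Theta\big(x_j-\gamma_j\hat S(x_j)\big),\qquad\hat\theta_N=x_{N+1}.\tag{5}
$$

Here the projection is Euclidean, and $\gamma_j$ is the power of two in $[1/(\mu j),\,2/(\mu j))$.

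**1.3. The consistency results.** We write $|x|$ for the Euclidean norm, $\|Y\|$ for the operator norm and $\|Y\|_2=(\operatorname{tr}Y^*Y)^{1/2}$. The letter $C$ denotes absolute constants, and $C_k$ denotes constants depending only on $k$, at most exponentially.

Suppose that

$$
H_\theta=\beta\sum_rJ_rK_r.\tag{6}
$$

The sum is finite, and each $K_r$ is a nonrandom real combination of terms whose coefficients have absolute sum at most 1. Write $r\sim i$ if a term occurring in $K_r$ has $i$ in its support. The couplings $J_r$ are independent. Each $J_r$ is either Gaussian with variance $s_r^2$ or satisfies $|J_r-\mathbb EJ_r|\le s_r$.

The conditions below are preserved if we increase $\beta$ and shrink the couplings in proportion. We may therefore take $\beta$ to be a positive integer, to be read as an upper bound on the inverse temperature.

**THEOREM 1.1.** *Consider the model (1) with Hamiltonian (6). Assume that for every site $i$,*

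(a) $\sum_{r\sim i}|\mathbb EJ_r|\le1$, *and*

(b) $\sum_{r\sim i}s_r^2\le1$.

*There are tuning constants, depending only on $n$, $k$ and $\beta$, such that with probability at least $1-1/n$ over the couplings, the estimator (5) satisfies*

$$
\mathbb E_\theta|\hat\theta_N-\theta|^2\le\frac{n^{Ck^2\beta^2}}N\qquad\text{for all }N\ge2.
$$

*Here $\mathbb E_\theta$ averages over the measurements and the random choices of the algorithm. The bound is attained using at most $N(\beta n^k\log N)^C$ quantum gates and classical operations.*

In particular, for fixed $k$ and $\beta$, any accuracy $\varepsilon$ is reached in time $\mathrm{poly}(n)\,\varepsilon^{-2}$, up to logarithmic factors. The estimator is not told the $K_r$, the laws of the couplings, or which coordinates of $\theta$ vanish.

Without disorder, the temperature leaves the exponent of $n$.

**THEOREM 1.2.** *For qubits, suppose that $\sum_{a:\,i\in\operatorname{supp}P_a}|\theta_a|\le\beta$ for every site $i$. Then, with tuning constants depending only on $n$, $k$ and $\beta$, and with the same bound on the running time,*

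$$
\mathbb E_\theta|\hat\theta_N-\theta|^2\le\frac{e^{C_k\beta^2}n^{Ck}}N\qquad\text{for all }N\ge2.
$$

This covers summable power laws, mean field interactions of Curie–Weiss type, and arbitrary unknown weighted graphs with bounded weighted degree. For comparison, Bergamaschi [4] learns an unknown lattice Hamiltonian in time $n^{\mathrm{poly}(\beta)}$, though from only logarithmically many copies.

Both theorems rest on an inequality that uses no locality, either of the true Hamiltonian or of the trial one.

**LEMMA 1.3.** *Let $x\ne\theta$ be points of $\Theta$, and put $V=H_x-H_\theta$. For every $W\in\mathcal W$ and $t\in\mathbb R$,*

$$
\operatorname{tr}\big(\rho_\theta\,\mathcal A_{x,W}(V)\big)\ge\frac{e^{-2\pi|t|}\,\big\|[V,L_{x,W}(t)]\rho_\theta^{1/2}\big\|_2^5}{2^{11}\Lambda^6\|V\|^3}.
$$

Several parts of the method are due to others. The drift of an observable under a trial Gibbs sampler is Bergamaschi's stationarity test [4], and he notes its resemblance to pseudolikelihood. Yang [20] runs projected stochastic approximation on this drift for lattice Hamiltonians, so (5) is a variant of his scheme. The identity (10), from which we derive Lemma 1.3, is a version of the entropy production formula of Bergamaschi, Chen and Vazirani [5].

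What we add is a proof that the score identifies the parameter without geometry and inside a glassy phase. The main step for Theorem 1.1 is a bound on nested commutators under the quenched Gibbs state (Lemma 2.5). An annealed bound of this kind, for SYK, appears in [1]. To obtain the quenched one, we use the idea of [9, Lemma 1.2]: a sum of centered variables with weakly dependent coefficients has a small second moment, whatever the phase. We apply it to the couplings in place of the spins.

**1.4. Application to quantum spin glasses.** Let $X_i,Y_i,Z_i$ be the Pauli matrices at site $i$, and let the $g_{ij}$ be independent standard Gaussians or random signs. The transverse-field Sherrington–Kirkpatrick model and the Heisenberg spin glass have the Hamiltonians

$$
\frac1{\sqrt n}\sum_{i<j}g_{ij}Z_iZ_j+h\sum_iX_i\qquad\text{and}\qquad\frac1{\sqrt n}\sum_{i<j}g_{ij}(X_iX_j+Y_iY_j+Z_iZ_j).
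$$

Both satisfy (a) and (b) once a constant is absorbed into $\beta$. So does the quantum $p$-spin glass, in which every monomial on $p$ sites has an independent centered Gaussian coefficient with variance of order $n^{1-p}$.

The first model breaks replica symmetry at low temperature and small $h$ [16]. It is also easy to see that the annealed approximation fails for it. In the Gaussian case, Jensen's inequality gives $\mathbb EZ\ge2^ne^{\beta^2(n-1)/4}$, whereas $Z\le2^ne^{O(\beta n)}$ with high probability. To our knowledge, even a polynomial bound on the number of copies was not known for these models at all temperatures.

**1.5. Application to the SYK model.** For even $q$, the SYK model gives every fermionic monomial of degree $q$ an independent centered Gaussian coefficient with variance $(q-1)!/n^{q-1}$. Condition (b) holds, and Theorem 1.1 achieves in polynomial time the sample bound $n^{O(\beta^2)}\varepsilon^{-2}$ of [1], for every fixed even $q$. One may add any nonrandom interaction satisfying (a), or use unequal variances. For the standard model with $q=4$, polynomial time is due to [18], whose sample bound has a better exponent.

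**1.6. Open problems.** Our polynomials have large degree, and the measurements involve simulating the trial Hamiltonian on the whole system. We do not know (i) whether the exponent in Theorem 1.1 can be made independent of $\beta$, (ii) whether $O(\log n)$ copies suffice for coordinatewise accuracy in Theorem 1.2, as they do classically, or (iii) whether single-site measurements and classical computation would be enough.

**1.7. A counterexample.** The random signs behind condition (b) are essential: a bound on the sum of the squared couplings at each site does not suffice. Take

$$
H_\theta=-\frac\beta{\sqrt n}\sum_{i<j}Z_iZ_j.
$$

Reversing $j\le n/2$ spins of a constant configuration costs energy at least $\beta j\sqrt n$. So the nonconstant configurations have total probability at most $(1+e^{-\beta\sqrt n})^n-1$. The same argument applies to $\theta/2$, with $\beta/2$ in place of $\beta$. Hence $\rho_\theta$ and $\rho_{\theta/2}$ are at trace distance $O(ne^{-\beta\sqrt n/2})$, and polynomially many copies cannot distinguish them. Yet $|\theta-\theta/2|=\beta\sqrt{(n-1)/8}$.

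## 2. A finite sample result and proofs.

Throughout this section $H=H_\theta$, $\rho=\rho_\theta$, $G=H_x$, $v=x-\theta$ and $V=H_v$. Note that $\|V\|\le\sqrt m\,|v|$. For $\theta\in\Theta$ define

$$
\kappa(\theta)=\inf_{x\in\Theta,\;x\ne\theta}\;\max_{W\in\mathcal W}\;\sup_{t\in\mathbb R}\;\frac{e^{-2|t|}\,\|[V,L_{x,W}(t)]\rho^{1/2}\|_2}{|v|}.\tag{7}
$$

**THEOREM 2.1.** *Let $\theta\in\Theta$, and suppose that*

$$
\mu\le\frac{\kappa(\theta)^5}{2^{11}|\mathcal W|\,m^{3/2}\Lambda^6}.
$$

*Then*

$$
\mathbb E_\theta|\hat\theta_N-\theta|^2\le\frac{4m^2\Lambda^6}{\mu^2N}.
$$

*At the cost of adding $1/N$ to this bound, the estimator can be implemented with $N\cdot\mathrm{poly}(|\mathcal W|,\Lambda,\log(N/\mu))$ gates and classical operations.*

The argument has two parts. We first prove Theorem 2.1, which reduces everything to a lower bound on $\kappa(\theta)$. We then bound $\kappa(\theta)$, for random couplings by Lemmas 2.3–2.5 and for nonrandom ones by Lemmas 2.3 and 2.6.

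**LEMMA 2.2.** *For $x\in\Theta$ and $W\in\mathcal W$ we have $\|L_{x,W}\|\le\Lambda/2$. A measurement of one copy of $\rho$ produces a vector $\hat S(x)$ with mean $S(x)$ and norm $m\Lambda^3$. Its outcome can be sampled to within total variation distance $\eta$ in time $\mathrm{poly}(|\mathcal W|,\Lambda,\log(1/\eta))$.*

PROOF. With $\lambda_j=(j+\frac12)\pi$, the partial fraction expansion of $\tanh$ reads

$$
\frac{\tanh u}u=\sum_{j\ge0}\frac2{\lambda_j^2}\cdot\frac1{1+u^2/\lambda_j^2},\qquad\sum_{j\ge0}\frac2{\lambda_j^2}=1.
$$

This is the characteristic function of a random variable $\tau$ whose law is a mixture of Laplace distributions, and $\mathbb P(|\tau|>u)\le e^{-\pi u/2}$. Consequently,

$$
TY=\tfrac14\big[G,\ \mathbb E\,Y(\tau/4)\big].\tag{8}
$$

Say that a matrix has *weight* $w$ if it equals $w\,\mathbb EU$, where $U$ is a random product of signs, monomials and unitaries $e^{\pm i\tau G/4}$. Weights add under sums, multiply under products and are unchanged by adjoints. They can be increased by mixing $U$ with $\pm I$.

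The matrix $G$ has weight $\Lambda$. By (8), applying $T$ multiplies the weight by $\Lambda/2$. So $L$ has weight $\frac12(1+\Lambda/2)\le\Lambda/2$, which bounds its norm. By (3), $\mathcal A_{x,W}(P_a)$ has weight $\Lambda^2+\Lambda^3/4\le\Lambda^3$. The corresponding $U$ has a bounded number of factors, and these rules say how to sample it.

Choose $a$ and $W$ uniformly, and sample $U$ with $\Lambda^3\mathbb EU=\mathcal A_{x,W}(P_a)$. Prepare a control qubit in the state $|+\rangle$, apply controlled $U$ to $\rho$, and measure $X$ on the control. The outcome is a sign $\epsilon$ with conditional mean $\operatorname{Re}\operatorname{tr}(\rho U)$. Let $\hat S(x)$ be $m\Lambda^3\epsilon$ times the $a$th coordinate vector. It has the stated mean and norm.

For the cost, truncate $\tau$ at $C\log(2/\eta)$ and sample all variables to finite precision. If $G$ is a combination of $m$ Pauli strings on at most $n$ qubits, with coefficients of absolute sum at most $\Lambda$, then controlled $e^{itG}$ can be implemented to error $\eta$ with $\mathrm{poly}(n,m,\Lambda|t|,\log(1/\eta))$ gates [6]. This gives the claim. □

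PROOF OF LEMMA 1.3. Let $B=(2\cosh(\operatorname{ad}_G/4))^{-1}W$. This matrix is Hermitian, and by (2), $B(i/4)=L$ and $B(-i/4)=L^*$. For $z=t+iy$ with $|y|\le1/4$, define

$$
f(z)=\rho^{1/4+iz}B(z)\rho^{1/4-iz},\qquad u(t,y)=\|f(t+iy)\|_2^2.
$$

The function $f$ is analytic. Since $\log\rho=-H-(\log Z)I$,

$$
f'(z)=i\rho^{1/4+iz}[V,B(z)]\rho^{1/4-iz},\qquad(\partial_t^2+\partial_y^2)u=4\|f'\|_2^2.\tag{9}
$$

Also $f(\bar z)=f(z)^*$, so $u$ is even in $y$. The Poisson kernel of the strip for its upper edge, and its Fourier transform, are

$$
\Pi(t,y)=\frac{\cos2\pi y}{\cosh2\pi t-\sin2\pi y},\qquad\int_{\mathbb R}\Pi(t,y)e^{i\nu t}\,dt=\frac{\sinh(\nu(y+1/4))}{\sinh(\nu/2)},
$$

where the value at $\nu=0$ is defined by continuity. We claim that

$$
\operatorname{tr}\big(\rho\,\mathcal A_{x,W}(V)\big)=4\int_{-1/4}^{1/4}\int_{\mathbb R}\Pi(t,y)\,\|f'(t+iy)\|_2^2\,dt\,dy.\tag{10}
$$

Expanding in an eigenbasis of $G$ gives a finite sum $u(t,y)=\sum_\nu e^{i\nu t}u_\nu(y)$ over distinct real $\nu$, with each $u_\nu$ smooth and even. By (9) and two integrations by parts, the right side of (10) equals

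$$
\sum_\nu\int_{-1/4}^{1/4}(u_\nu''-\nu^2u_\nu)\frac{\sinh(\nu(y+1/4))}{\sinh(\nu/2)}\,dy=\sum_\nu\Big(u_\nu'(\tfrac14)-\nu\tanh(\nu/4)\,u_\nu(\tfrac14)\Big).
$$

Here we used $u_\nu(-\frac14)=u_\nu(\frac14)$ and $\coth(\nu/2)-1/\sinh(\nu/2)=\tanh(\nu/4)$. For the first summand, (9) gives

$$
\sum_\nu u_\nu'(\tfrac14)=\partial_yu(0,\tfrac14)=-2\operatorname{Re}\operatorname{tr}(\rho L^*[V,L])=\operatorname{tr}\big(\rho(L^*LV+VL^*L-2L^*VL)\big).
$$

For the second, $u(t,\frac14)=\operatorname{tr}(\rho\,e^{it\operatorname{ad}_G}(L^*L))$, and therefore

$$
\sum_\nu\nu\tanh(\nu/4)\,u_\nu(\tfrac14)=\operatorname{tr}\big(\rho[G,T(L^*L)]\big)=\operatorname{tr}\big(\rho[V,T(L^*L)]\big).
$$

The last equality holds because $\rho$ commutes with $H$. Comparing with (3) proves (10).

We next bound $f''$. The three lines theorem and Lemma 2.2 give $\|B(z)\|\le\Lambda/2$ throughout the strip. Hölder's inequality gives $\|\rho^{1/4+iz}Y\rho^{1/4-iz}\|_2\le\|Y\|$ there. Differentiating (9),

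$$
\|f''(z)\|_2\le\|[H,[V,B(z)]]\|+\|[V,[G,B(z)]]\|\le4\Lambda^2\|V\|.
$$

Now fix $t$, and put

$$
h=\|f'(t+i/4)\|_2=\|[V,L(t)]\rho^{1/2}\|_2,\qquad\delta=\frac h{16\Lambda^2\|V\|}.
$$

Since $h\le\Lambda\|V\|$, we have $\delta\le1/32$. On the rectangle $|t'-t|\le\delta$, $0<\frac14-y\le\delta$, the bound on $f''$ shows that $\|f'(t'+iy)\|_2\ge h/2$. On the same rectangle,

$$
\Pi(t',y)\ge\frac{4(\frac14-y)}{\cosh2\pi t'}\ge2(\tfrac14-y)e^{-2\pi|t|}.
$$

Thus (10) is at least $2h^2\delta^3e^{-2\pi|t|}$, which is the stated bound. □

PROOF OF THEOREM 2.1. By linearity, $v\cdot S(x)$ is the average over $W$ of $\operatorname{tr}(\rho\,\mathcal A_{x,W}(V))$. Each of these numbers is nonnegative by Lemma 1.3. Keeping only the best $W$, and using $e^{-2\pi|t|}\ge(e^{-2|t|})^5$, we obtain

$$
(x-\theta)\cdot S(x)\ge\frac{\kappa(\theta)^5|v|^5}{2^{11}|\mathcal W|\Lambda^6\|V\|^3}\ge\mu|x-\theta|^2\qquad(x\in\Theta,\ x\neq\theta).\tag{11}
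$$

Let $\Gamma=m\Lambda^3$ and $e_j=\mathbb E_\theta|x_j-\theta|^2$. Projection onto $\Theta$ does not increase the distance to $\theta$. So (11) and Lemma 2.2 give

$$
e_{j+1}\le(1-2\mu\gamma_j)e_j+\gamma_j^2\Gamma^2\le\Big(1-\frac2j\Big)e_j+\frac{4\Gamma^2}{\mu^2j^2}.
$$

Since $|S(x)|\le\Gamma$, (11) also shows that $|x-\theta|\le\Gamma/\mu$ on $\Theta$. Hence $e_j\le4\Gamma^2/(\mu^2j)$ for $j\le4$. This extends to all $j$ by induction, because $(j-1)/j^2\le1/(j+1)$.

It remains to consider finite precision. By sign symmetry, projecting onto $\Theta$ is a convex quadratic program with $n+m$ linear constraints. Such programs with rational data can be solved exactly in polynomial time [15]. After each projection, round the coordinates toward zero so that the point moves by at most $\eta$. The point stays in $\Theta$, and the recursion acquires an extra term $4\Lambda\eta$. Perform each measurement to accuracy $\eta$ in total variation. Since $\Theta$ has diameter at most $2\Lambda$, the two changes add at most $4\Lambda N\eta+4\Lambda^2N\eta$ to the bound. Take $\eta=1/(8\Lambda^2N^2)$. □

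We turn to the lower bounds on $\kappa(\theta)$. The first task is to recover a coefficient of $V$ from its commutators. Averaging over local conjugations is a standard way to do this; see, for example, [1].

Say that a monomial $P$ *extends* a monomial $Q$ if they have the same factor at every site of $\operatorname{supp}Q$. For a term $Q$, let

$$
V_Q=\sum_{a:\,P_a\text{ extends }Q}v_a\,QP_a.
$$

Put $\alpha=(9n)^{-k}/(2\sqrt m)$, and note that $\alpha\ge n^{-Ck}$.

**LEMMA 2.3.** *For every term $Q$, the matrix $V_Q$ is an average of matrices $\omega\,U[V,W]$ with $|\omega|=1$ and $U,W\in\mathcal W$. For at least one term $Q$,*

$$
|\operatorname{tr}(\rho V_Q)|\ge\alpha|v|.
$$

PROOF. The monomials $W$ supported within $\operatorname{supp}Q$ form a group modulo phases. Each term $P$ defines a character $\chi_P$ of this group by $WPW=\chi_P(W)P$. Testing on single-site monomials shows that $\chi_Q$ is nontrivial, and that $\chi_P=\chi_Q$ exactly when $P$ extends $Q$. (For fermions, a monomial of even degree anticommutes with precisely the Majorana operators it contains.) By orthogonality of characters,

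$$
V_Q=\operatorname{avg}_W\chi_Q(W)\,Q(WVW-V)=\operatorname{avg}_W\chi_Q(W)\,QW[V,W].
$$

This proves the first assertion.

For the second, let $Q=P_c$ maximize $(9n)^{|\operatorname{supp}P_c|}|v_c|$. Then $|v_c|\ge(9n)^{-k}\max_a|v_a|\ge2\alpha|v|$. At most $(3n)^j$ terms extend $Q$ by $j$ further sites, and each has a coefficient of size at most $(9n)^{-j}|v_c|$. Hence

$$
\|V_Q-v_cI\|\le|v_c|\sum_{j\ge1}3^{-j}=|v_c|/2,
$$

and the assertion follows. □

For Theorem 1.1 we must show that applying a monomial to $\rho$ very rarely changes the energy by more than a multiple of $\log n$. The triangle inequality is useless here, since the sum of the absolute couplings at a site grows like a power of $n$. The needed cancellation comes from the next lemma, which plays the role of [9, Lemma 1.2]. It is a discrete form of the usual second moment bound for a Gaussian divergence.

Fix finitely many numbers $c_r\ge0$. For a smooth matrix-valued function $Y$ of $\xi=(\xi_r)$, define the seminorm

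$$
|||Y|||=\sup\big(\mathbb E\|Y(\xi)\|_2^2\big)^{1/2}.
$$

The supremum is over all laws under which the $\xi_r$ are independent and centered, with $|\xi_r|\le c_r$.

**LEMMA 2.4.** *Let $\mathcal R$ be a set of indices, and let $w=\sum_{r\in\mathcal R}c_r^2$. Suppose that $|||Y_r|||\le A$ and $|||\partial Y_r/\partial\xi_q|||\le A'$ for all $q,r\in\mathcal R$. Then*

$$
\Big|\Big|\Big|\sum_{r\in\mathcal R}\xi_rY_r\Big|\Big|\Big|\le\sqrt w\,A+2wA'.
$$

PROOF. A superscript $q$ will mean that $\xi_q$ has been set to zero. The class of laws is closed under multiplying a coordinate by a number in $[0,1]$. Therefore $|||Y^q|||\le|||Y|||$, and integrating along the $q$th coordinate gives

$$
|||Y-Y^q|||\le c_q\,|||\partial Y/\partial\xi_q|||.
$$

It follows that $|||\sum_r\xi_r(Y_r-Y_r^r)|||\le wA'$.

Now expand $\mathbb E\|\sum_r\xi_rY_r^r\|_2^2$, using the inner product $\langle Y,Y'\rangle=\operatorname{tr}Y^*Y'$. The diagonal terms contribute at most $wA^2$. For $q\ne r$,

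$$
\mathbb E\,\xi_r\xi_q\langle Y_r^r,Y_q^q\rangle=\mathbb E\,\xi_r\xi_q\langle Y_r^r-Y_r^{rq},\,Y_q^q-Y_q^{rq}\rangle.
$$

Indeed, each of the three additional inner products on the right is independent of $\xi_q$ or of $\xi_r$, and so contributes zero. The right side has modulus at most $c_r^2c_q^2A'^2$. The second moment is thus at most $wA^2+w^2A'^2$, and the lemma follows. □

**LEMMA 2.5.** *Under the assumptions of Theorem 1.1, for every $U\in\mathcal W$ and every integer $\ell\ge1$,*

$$
\mathbb E\,\big\|\operatorname{ad}_H^\ell(U)\,\rho^{1/2}\big\|_2^2\le(20k\ell\beta^2)^{2\ell},
$$

*where the expectation is over the couplings.*

PROOF. It is enough to treat bounded couplings. Indeed, replace a Gaussian $J_r$ by its mean plus $p$ independent variables $\pm s_r/\sqrt p$, each regarded as a separate coupling of $K_r$. This preserves (a) and (b). The quantity under the expectation is continuous and of polynomial growth in $\theta$, so we may let $p\to\infty$.

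Put $\xi_r=\beta(J_r-\mathbb EJ_r)$ and $c_r=\beta s_r$, and regard $\theta$ as an affine function of $\xi$.

We first control derivatives of the state. For a sequence $\mathbf a=(a_1,\dots,a_p)$ of indices of terms, let

$$
\Psi_{\mathbf a}=2^pZ^{-1/2}\,\frac{\partial^pe^{-H/2}}{\partial\theta_{a_1}\cdots\partial\theta_{a_p}}.
$$

For the empty sequence this is $\rho^{1/2}$. By Duhamel's formula, $(-1)^pZ^{1/2}\Psi_{\mathbf a}$ is the average of

$$
e^{-t_0H/2}P_{a_{\pi(1)}}e^{-t_1H/2}\cdots P_{a_{\pi(p)}}e^{-t_pH/2}
$$

over permutations $\pi$ and over the simplex $t_0+\dots+t_p=1$. Hölder's inequality for Schatten norms, with exponents $2/t_j$, bounds the norm $\|\cdot\|_2$ of each such product by $Z^{1/2}$. Hence

$$
\|\Psi_{\mathbf a}\|_2\le1,\qquad\frac{\partial\Psi_{\mathbf a}}{\partial\theta_c}=\tfrac12\Psi_{(\mathbf a,c)}+\tfrac12\operatorname{tr}(\rho P_c)\,\Psi_{\mathbf a}.\tag{12}
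$$

The partition function enters the second formula only through a scalar of modulus at most 1. This is why no information about the phase is required.

Let $D=2k\ell$. By a *word* we mean a function of the form

$$
F=2^{-j}\,[O_j,[\dots,[O_1,U']\dots]]\;\Psi_{\mathbf a},
$$

where $U'$ is a monomial, $|\operatorname{supp}U'|+kj\le D$, and each letter $O_i$ is either $H$ or a term. The *degree* of the word is the number of letters equal to $H$. Let $M_d$ be the supremum of $|||F|||$ over words of degree $d\le\ell$, and put $M_{-1}=0$.

If $O_1$ is a term, then $\frac12[O_1,U']$ is either zero or a phase times a monomial with at most $k$ more sites. We may then remove this letter, keeping both the degree and the constraint. In particular $M_0\le1$, and for $d\ge1$ we may assume that $O_1=H$.

Let $\mathcal R$ be the set of $r$ such that $r\sim i$ for some $i\in\operatorname{supp}U'$. All other $K_r$ commute with $U'$. Thus

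$$
F=\sum_{r\in\mathcal R}(\beta\,\mathbb EJ_r+\xi_r)\,Y_r,
$$

where $Y_r$ is obtained from $F$ by putting $K_r$ in place of $O_1$. By (a) and (b),

$$
\sum_{r\in\mathcal R}\beta|\mathbb EJ_r|\le D\beta,\qquad\sum_{r\in\mathcal R}c_r^2\le D\beta^2.
$$

Each $Y_r$ is a combination of words of degree $d-1$, with coefficients of absolute sum at most 1. So $|||Y_r|||\le M_{d-1}$.

In the same way, $\partial/\partial\xi_q$ is a combination of the $\partial/\partial\theta_c$ with coefficients of absolute sum at most 1. Applied to a word of degree $d-1$, the derivative $\partial/\partial\theta_c$ either replaces one of the $d-1$ letters $H$ by $P_c$, or acts on $\Psi_{\mathbf a}$ as in (12). Hence

$$
|||\partial Y_r/\partial\xi_q|||\le(d-1)M_{d-2}+M_{d-1}.
$$

Lemma 2.4, together with $\beta\ge1$ and $d\le D$, now gives

$$
\begin{aligned}
M_d&\le(D\beta+\sqrt D\,\beta)M_{d-1}+2D\beta^2\big((d-1)M_{d-2}+M_{d-1}\big)\\
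&\le4D\beta^2M_{d-1}+2D^2\beta^2M_{d-2}.
\end{aligned}
$$

By induction, $M_d\le(5D\beta^2)^d$. Finally, $2^{-\ell}\operatorname{ad}_H^\ell(U)\rho^{1/2}$ is a word of degree $\ell$. □

PROOF OF THEOREM 1.1. By (a) and (b), each $\theta_a$ has mean of size at most $\beta$ and variance at most $\beta^2$. So $\mathbb E\sum_a|\theta_a|\le2\beta m$. Taking $b=4\beta mn$, we have $\theta\in\Theta$ with probability at least $1-1/(2n)$.

Work in an eigenbasis of $H$, with eigenvalues $E_j$ and Gibbs weights $p_j=e^{-E_j}/Z$. For an integer $\ell\ge1$, put $\Omega=20e\,k\ell\beta^2$ and

$$
\zeta(U)^2=\sum_{j,l:\,|E_j-E_l|>\Omega}p_l|U_{jl}|^2\le\Omega^{-2\ell}\big\|\operatorname{ad}_H^\ell(U)\rho^{1/2}\big\|_2^2.
$$

Lemma 2.5 gives $\mathbb E\zeta(U)^2\le e^{-2\ell}$. By Markov's inequality, the event

$$
\zeta(U)\le\frac\alpha{4\sqrt m}\quad\text{for all }U\in\mathcal W\tag{13}
$$

fails with probability at most $16m|\mathcal W|\alpha^{-2}e^{-2\ell}$. This is at most $1/(2n)$ for $\ell=\lceil Ck\log n\rceil$. Fix this $\ell$, and fix couplings for which $\theta\in\Theta$ and (13) holds.

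Let $x\in\Theta$. By Lemma 2.3 there are $U,W\in\mathcal W$ such that $X=[V,W]$ satisfies

$$
\alpha|v|\le|\operatorname{tr}(\rho UX)|=\Big|\sum_{j,l}p_lU_{lj}X_{jl}\Big|.
$$

By the Cauchy–Schwarz inequality and (13), the pairs with $|E_j-E_l|>\Omega$ contribute at most $\zeta(U)\|X\|\le\alpha|v|/2$. For the other pairs, $p_l\le e^\Omega\min(p_j,p_l)$. Since $\sum_{j,l}p_l|U_{lj}|^2=1$, we get

$$
\frac{\alpha|v|}2\le e^{\Omega/2}\Big(\sum_{j,l}\min(p_j,p_l)|X_{jl}|^2\Big)^{1/2}.
$$

By (2), $W=L+L^*$. Thus $X=Y-Y^*$ with $Y=[V,L]$. The square root above is a norm of $X$ that is invariant under adjoints, so it is at most $2\|Y\rho^{1/2}\|_2$. Taking $t=0$ in (7), we conclude that

$$
\kappa(\theta)\ge\tfrac14\alpha e^{-\Omega/2}\ge n^{-Ck^2\beta^2}.
$$

Choose $\mu$ according to this lower bound, and apply Theorem 2.1. □

In the last proof, the cutoff $\Omega$ had to be of order $\log n$ because an error was measured in the operator norm. For Theorem 1.2 we compare the error with the signal itself, namely

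$$
R=\max_{W\in\mathcal W}\|[V,W]\rho^{1/2}\|_2.
$$

By Lemma 2.3,

$$
\|V_Q\rho^{1/2}\|_2\le R\ \text{ for every term }Q,\qquad R\ge\alpha|v|.\tag{14}
$$

From now on the sites are qubits. If a monomial $Q$ has single-site factors $A_1,\dots,A_j$, let $D_Q=\operatorname{ad}_{A_1}\cdots\operatorname{ad}_{A_j}$; these maps commute. Define the seminorm

$$
\mathcal I(Y)=\sum_{Q\text{ a term}}\|D_QY\|.
$$

Part (ii) of the next lemma is a summed Lieb–Robinson bound for multiple commutators; compare [7].

**LEMMA 2.6.** *Let $b=\beta$ and $x\in\Theta$. For every matrix $Y$ and real $t$,*

(i) $\|[V,Y]\rho^{1/2}\|_2\le\mathcal I(Y)\,R$, *and*

(ii) $\mathcal I(Y(t))\le e^{k8^k\beta|t|}\,\mathcal I(Y)$.

PROOF. Left multiplication by a single-site Pauli matrix $A$ is the sum of right multiplication by $A$ and $\operatorname{ad}_A$. These maps commute for distinct sites. Expanding their product over the factors of a term $P$ gives

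$$
PY=YP+\sum_{Q\ne I:\;P\text{ extends }Q}(D_QY)\,QP.
$$

Hence $[V,Y]=\sum_Q(D_QY)V_Q$, and (i) follows from (14).

For (ii), take $t\ge0$; negative $t$ is similar. If $P_a$ and $Q$ have disjoint supports, then $D_Q$ commutes with $\operatorname{ad}_{P_a}$. These terms of $G$ only conjugate $D_QY(t)$ by a unitary. Therefore

$$
\|D_QY(t)\|\le\|D_QY\|+\int_0^t\sum_{a:\,\operatorname{supp}P_a\cap\operatorname{supp}Q\ne\emptyset}|x_a|\,\|D_Q[P_a,Y(u)]\|\,du.
$$

For such an $a$, write $Q=Q_1Q_2$, with $Q_1$ supported inside $\operatorname{supp}P_a$ and $Q_2$ outside it. The map $D_{Q_1}$ has norm at most $2^k$, and $D_{Q_2}$ commutes with $\operatorname{ad}_{P_a}$. The product rule for commutators gives

$$
\|D_Q[P_a,Y(u)]\|\le2^k\sum_A\|D_{AQ_2}Y(u)\|,
$$

where $A$ runs over the single-site factors of $P_a$. Since $Q_1\ne I$, the monomial $Q'=AQ_2$ is again a term.

Now sum over $Q$. Given $Q'$, there are at most $k$ choices of $A$. The terms $P_a$ containing $A$ have $\sum|x_a|\le\beta$, and for each of them there are at most $4^k$ choices of $Q_1$. Thus

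$$
\mathcal I(Y(t))\le\mathcal I(Y)+k8^k\beta\int_0^t\mathcal I(Y(u))\,du,
$$

and Gronwall's inequality yields (ii). □

PROOF OF THEOREM 1.2. Take $b=\beta$, so that $\theta\in\Theta$. Let $x\in\Theta$, and let $W$ attain the maximum defining $R$.

The matrix $[G,W]$ is a combination of monomials on at most $2k$ sites, with coefficients of absolute sum at most $2k\beta$. Since $D_Q$ annihilates a monomial whose support does not contain that of $Q$, we have $\mathcal I([G,W])\le C_k\beta$. Writing $W(t)-W=i\int_0^t[G,W](u)\,du$ and using Lemma 2.6(ii),

$$
\mathcal I(W(t)-W)\le C_k\beta|t|\,e^{C_k\beta|t|}.
$$

Let $\varphi$ be the centered Gaussian density with standard deviation $\varsigma=1/(C_k'\beta)$, and let $\widetilde W=\int\varphi(t)W(t)\,dt$. If $C_k'$ is a sufficiently large multiple of $C_k$, then $\varsigma\le1$ and $\mathcal I(\widetilde W-W)\le1/2$. By Lemma 2.6(i) and (14),

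$$
\|[V,\widetilde W]\rho^{1/2}\|_2\ge R/2\ge\alpha|v|/2.
$$

On the other hand, (2) says that $W=L+L(-i/2)$. Shifting the contour of integration,

$$
\widetilde W=\int\big(\varphi(t)+\varphi(t+i/2)\big)L(t)\,dt,\qquad|\varphi(t+i/2)|=e^{1/(8\varsigma^2)}\varphi(t).
$$

Since $\int\varphi(t)e^{2|t|}\,dt\le C$, it follows that

$$
\|[V,\widetilde W]\rho^{1/2}\|_2\le Ce^{1/(8\varsigma^2)}\,\sup_te^{-2|t|}\,\|[V,L(t)]\rho^{1/2}\|_2.
$$

The two bounds on $\|[V,\widetilde W]\rho^{1/2}\|_2$ give $\kappa(\theta)\ge e^{-C_k\beta^2}n^{-Ck}$. Theorem 2.1, with $\mu$ chosen accordingly, finishes the proof. □
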